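\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\oQ}{\overline{\mathbb Q}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\fp}{\mathfrak p}
\newcommand{\En}{\mathsf E}
\newcommand{\Di}{\mathsf D}
\newcommand{\Ma}{\mathsf M}
\newcommand{\hcan}{h_{\mathrm{can}}}
\DeclareMathOperator{\ord}{ord}
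\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}

\title[Heights of stable pairs]{Heights of stable pairs and continuity of the
K\"ahler--Einstein metric on the CM line bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the canonical height of a stable pair over a number field, defined
through integral models and K\"ahler--Einstein metrics, is a Weil height for the CM
line bundle on the whole KSBA moduli space. In particular it has the Northcott
property. We also show that the K\"ahler--Einstein metrics induce a continuous metric
on this line bundle.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Faltings height of an abelian variety over a number field is defined from the
variety alone, using its integral differential forms and their periods. It becomes a
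Diophantine tool through a comparison theorem: on the moduli space of principally
polarized abelian varieties it agrees, up to a logarithmic error, with a Weil height
for the Hodge bundle \cite{Fal83}. Thus it has the Northcott property, one of the
main ingredients in the proof of the Mordell conjecture.

Odaka \cite{Oda18} extended the definition to other polarized varieties by means of
an arithmetic Mabuchi functional, which had also been found by Berman. Andreasson and
Berman \cite{AB24} developed the theory for pairs. If $(X,\Delta)$ is a stable pair of
dimension $n$ over $\oQ$, the resulting invariant is, up to normalization,
\[
 \hcan(X,\Delta)=\inf\frac1{[F:\bQ]}
 \Big((n+1)\,\overline{(K_{\cX/\cO_F}+\mathcal D)}\cdot\overline\cL^{\,n}
       -n\,\overline\cL^{\,n+1}\Big).
\]
Here $(\cX,\cL)$ runs through the polarized integral models of $(X,K_X+\Delta)$ over
all number fields $F$, the divisor $\mathcal D$ is the closure of $\Delta$, and the
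metrics are the K\"ahler--Einstein ones (see Definition~\ref{def:height}). We call it
the \emph{canonical height}. The infimum takes the place of stable reduction, which
is not available in mixed characteristic in general.

On the geometric side there is a complete theory. Stable pairs of dimension $n$ and
volume $V$ for which $c\Delta$ is integral have a coarse moduli space $M=M_{n,V,c}$
over $\bQ$, the KSBA moduli space \cite{HMX18,Kol23}. It is projective
\cite{Fuj18,KP17}, and the CM line bundle $\lambda$ is ample on it \cite{PX17}. The
question corresponding to Faltings' theorem is whether $\hcan$ is comparable to a
Weil height $h_\lambda$ for this line bundle. Our main result answers it, with no
restriction on the singularities and with a bounded error.

\begin{theorem}[see Theorem~\ref{thm:comparison}]\label{thm:main}
The function $\hcan-h_\lambda$ is bounded on $M(\oQ)$.
\end{theorem}

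\begin{corollary}\label{cor:northcott}
Fix $n$, $V$, $c$ and a real number $T$. Up to isomorphism over $\oQ$, there are only
finitely many stable pairs $(X,\Delta)$ of dimension $n$ and volume $V$, with
$c\Delta$ integral, that are defined over a number field of degree at most $T$ and
satisfy $\hcan(X,\Delta)\le T$.
\end{corollary}

These statements include reducible pairs, pairs that are not klt, and components of
$M$ that contain no smooth variety. The comparison is uniform as a pair approaches
any of these, at any place.

The earlier results closest to ours concern the models of one variety. Odaka
\cite[Theorem 1.1]{Oda18} showed that a model with suitably mild singularities, if
there is one, minimizes the functional. Andreasson and Berman \cite{AB24} proved
variational principles for pairs, expressed the height of a klt model as a limit of
periods, and computed it for $\bP^1$ with three weighted points. We know of no
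published comparison with a Weil height on $M$ for $n\ge2$.

At the infinite places we obtain more than boundedness.

\begin{theorem}[= Corollary~\ref{cor:metric}]\label{thm:mainmetric}
The metric on $\lambda$ induced by the K\"ahler--Einstein metrics of the fibers is
continuous on $M(\bC)$.
\end{theorem}

For stable curves this goes back to Wolpert \cite{Wol90}. Song, Sturm and Wang
\cite{SSW20} proved it on the closure of the locus of canonically polarized
manifolds. Uniform estimates for K\"ahler--Einstein potentials in one-parameter
stable families are due to Di Nezza, Guedj and Guenancia \cite{DGG23}. Our argument
is variational and requires no smoothing.

The constant in Theorem~\ref{thm:main} is not made explicit. At finitely many primes,
depending only on $M$, we show that a fixed projective model is within a bounded
amount of the infimum, but not that the infimum is attained. Fano varieties are not
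treated.

\subsection{Outline of the proof}
Take a family $f:(X,\Delta)\to S$ of stable pairs over a projective base. A
projective embedding gives every fiber a reference model and a reference metric,
whose height is $h_\lambda+O(1)$. We have to bound what can be gained by changing the
model or the metric. Both bounds come from one statement in characteristic zero,
Proposition~\ref{prop:frames}: on a modification of $X$, a generator of
$\cO_X(r(K_{X/S}+\Delta))$ is locally of the form
\begin{equation}\label{eq:frame}
 h\cdot(d\log x_1\wedge\dots\wedge d\log x_n)^{r},\qquad h\text{ regular}.
\end{equation}

\subsubsection*{The finite places}
A wedge of logarithmic differentials has no pole along any vertical divisor of any
integral model, whatever the residue characteristic. This is the principle behind the
weight functions of \cite{MN15} and the K\"ahler seminorm of \cite{Tem16}. Only
finitely many expressions \eqref{eq:frame} are needed, so one integer clears all their
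denominators. This bounds the discrepancies of all models of all fibers at once,
without resolution or inversion of adjunction in mixed characteristic. The remaining
term has the right sign by the Hodge index theorem, as in \cite{WX14,Oda18}.

\subsubsection*{The infinite places}
The K\"ahler--Einstein potential maximizes the Ding functional \cite{BG14}, so a
lower bound only requires a good test function. If all fibers are smooth, the zero
function will do. In general the volume form of the reference metric has unbounded,
or even infinite, mass. We use \eqref{eq:frame} to show that its growth near the
singularities is uniformly logarithmic. A test function of uniformly bounded energy
compensates for such growth. The same test function allows us to move potentials
between nearby fibers, which gives continuity.

\subsection{An example}
Consider curves acquiring a node $xy=t$. The relative dualizing sheaf is generated by
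$d\log x=-d\log y$, and the annulus $|t|\le|x|\le1$ has mass $2\pi\log(1/|t|)$ for the
associated volume form. In genus one this mass is the source of the logarithmic error
in Faltings' theorem. If the volume form is divided by the square of
$2-\log(|x|^2+|y|^2)$, the mass stays bounded as $t\to0$. When the log canonical class
is ample, a factor of this kind can be absorbed in a positively curved metric at a
bounded cost in energy. This is why Theorem~\ref{thm:main} has no logarithmic term.

\subsection{Organization}
Section~\ref{sec:basic} contains the definitions and the results we quote.
The expressions \eqref{eq:frame} are constructed in Section~\ref{sec:frames}. They are
applied to the finite places in Section~\ref{sec:finite} and to the infinite places in
Section~\ref{sec:infinite}, where Theorem~\ref{thm:mainmetric} is proved.
Theorem~\ref{thm:main} and Corollary~\ref{cor:northcott} are deduced in
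Section~\ref{sec:heights}.

\section{Basic tools and definitions}\label{sec:basic}

\subsection{Stable pairs and their moduli}

\begin{definition}
A \emph{stable pair} over a field of characteristic zero is a projective,
geometrically connected, semi-log canonical (slc) pair $(X,\Delta)$ with rational
boundary, such that $L=K_X+\Delta$ is ample. We write $n=\dim X\ge1$ and $V=L^n$. The
normalization of $X$ is $X^\nu$, and the pullback of $L$ to it is again denoted by $L$.

A \emph{stable family} over a smooth variety $S$ is a flat projective morphism
$f:(X,\Delta)\to S$ such that $\Delta$ contains no generic point and no codimension
one singular point of a fiber, $L=K_{X/S}+\Delta$ is $\bQ$-Cartier, and all fibers are
stable pairs. Its \emph{CM line bundle} is the Deligne pairing
$\lambda=\langle L,\dots,L\rangle$ of $n+1$ copies of $L$.
\end{definition}

Local sections of $rL$ are always regarded as rational relative $r$-canonical forms.
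Stable families, $L$ and $\lambda$ are compatible with base change. We use the
following facts.
\begin{itemize}
\item[(M1)] If $T\subset S$ is a reduced simple normal crossing (snc) divisor, then
$(X,\Delta+f^*T)$ is slc \cite[Corollary 4.55]{Kol23}.
\item[(M2)] The space $M$ is projective, and over $\oQ$ it has a finite cover that
carries a family inducing the covering map \cite{KP17,Kol23}. After resolving, we get
a surjection onto $M$ from a finite disjoint union of smooth projective varieties
carrying stable families.
\item[(M3)] The CM line bundle descends to an ample $\bQ$-line bundle on $M$
\cite{PX17}.
\end{itemize}

\begin{notation}\label{not:framed}
Let $f:(X,\Delta)\to S$ be a stable family over a smooth projective variety. A
\emph{framing} consists of a sufficiently divisible integer $r>0$ and the following
data:
\begin{enumerate}
\item morphisms $\iota:X\to\bP^a$ and $\jmath:S\to\bP^b$ such that $(\iota,f)$ is a
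closed embedding, with an isomorphism
$\cO_X(rL)\simeq\iota^*\cO(1)\otimes f^*\jmath^*\cO(-1)$;
\item an open set $X^\circ\subset X\setminus\Supp\Delta$ that is smooth over $S$ and
dense in every fiber.
\end{enumerate}
Put $B=X\setminus X^\circ$. On $X^\circ$ we have $\cO(rL)=(\Omega^n_{X/S})^{r}$. There
is a framing for which $\iota$ is an embedding, since $rL+f^*H$ is very ample for
suitable $r$ and very ample $H$. Framings can be pulled back along any morphism of
smooth projective bases. The fibers $X_s\subset\bP^a$ have degree $d=r^nV$.

We give $\cO(1)$ the Fubini--Study metric over $\bC$, and the metric defined by the
maximum of the coordinates over a non-archimedean valued field. The induced metric
$\|\cdot\|$ on $L$ is the \emph{reference metric}.
\end{notation}

\subsection{K\"ahler--Einstein metrics}
Let $(X,\Delta)$ be a complex stable pair with a reference metric, of curvature
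$\omega$. Its volume form is $\mu=|\ell|^{2/r}/\|\ell\|^{2/r}$, where $\ell$ is a
local generator of $rL$. Here $|\ell|^{2/r}$ means $|g|^{2/r}$ times Lebesgue measure if
$\ell=g\,(dz_1\wedge\dots\wedge dz_n)^r$. The measure $\mu$ is carried by $X^\circ$ and
may have infinite mass.

Potential theory is done on a resolution of $X^\nu$, component by component. Put
$dd^c=\frac{i}{2\pi}\partial\bar\partial$. The metric $\|\cdot\|e^{-u/2}$ on $L$ has
curvature $\omega_u=\omega+dd^cu$ and volume form $e^u\mu$. For bounded
$\omega$-plurisubharmonic ($\omega$-psh) $u$, let
\[
 \MA(u)=\frac{\omega_u^n}{V},\qquad
 \En(u)=\frac1{(n+1)V}\sum_{j=0}^n\int u\,\omega_u^j\wedge\omega^{n-j}.
\]
The energy $\En$ extends to all $\omega$-psh functions as an increasing concave
functional, continuous along decreasing sequences. On $\cE^1=\{\En>-\infty\}$ the
non-pluripolar product $\MA(u)$ is a probability measure. For $u,v\in\cE^1$ the
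function $v$ is $\MA(u)$-integrable, and
\begin{gather}
 \En(v)-\En(u)\le\int(v-u)\MA(u),\label{eq:concave}\\
 \int_{\{v<u\}}\MA(u)\le\int_{\{v<u\}}\MA(v).\label{eq:compare}
\end{gather}
See \cite{BEGZ10,BBGZ13} for these facts. By the theorem of Berman and Guenancia
\cite{BG14}, there is a unique $u_{\mathrm{KE}}\in\cE^1$ with
$\MA(u_{\mathrm{KE}})=e^{u_{\mathrm{KE}}}\mu$. The metric
$\|\cdot\|e^{-u_{\mathrm{KE}}/2}$ does not depend on the reference metric. We call it
the \emph{K\"ahler--Einstein metric} on $L$.

The Mabuchi and Ding functionals on $\cE^1$ are
\[
 \Ma(u)=\En(u)-\int u\MA(u)+\int\log\frac{\MA(u)}{\mu}\,\MA(u),\qquad
 \Di(v)=\En(v)-\log\int e^v\mu .
\]
The last term of $\Ma(u)$ is $+\infty$ unless $\MA(u)$ is absolutely continuous. It is
well defined, being the sum of $\int u_{\mathrm{KE}}\MA(u)$ and the entropy of $\MA(u)$
relative to a probability measure.

\begin{lemma}\label{lem:duality}
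We have $\min\Ma=\En(u_{\mathrm{KE}})=\max\Di$.
\end{lemma}

\begin{proof}
By Jensen's inequality, the last term of $\Ma(u)$ is at least
$\int v\MA(u)-\log\int e^v\mu$. With \eqref{eq:concave} this gives $\Ma(u)\ge\Di(v)$
for all $u,v\in\cE^1$. Both sides equal $\En(u_{\mathrm{KE}})$ for
$u=v=u_{\mathrm{KE}}$.
\end{proof}

\subsection{The canonical height}

\begin{definition}\label{def:height}
Let $(X,\Delta)$ be a stable pair over a number field $F$. A \emph{model} is a normal,
flat, projective $\cO_F$-scheme $\cX$ with generic fiber $X^\nu$, together with a
relatively ample $\bQ$-line bundle $\cL$ extending $L$. Let $E$ be a component of the
fiber over a prime $\fp$. Choose a generator $\ell$ of $r\cL$ at the generic point of
$E$, for $r$ sufficiently divisible. Let $ra_E$ be its order along $E$ as a rational
section of $\omega_{\cX/\cO_F}^{r}$. Set
\[
 h(\cX,\cL)=\frac1{[F:\bQ]}
 \Big(\overline\cL^{\,n+1}+(n+1)\sum_E a_E\,(\cL^n\cdot E)\Big),
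\]
where $(\cL^n\cdot E)=\deg_{\cL}(E)\log\#(\cO_F/\fp)$ and $\overline\cL$ carries the
K\"ahler--Einstein metrics. These may be unbounded, and the first term is defined by
the change of metric formula
\begin{equation}\label{eq:change}
 \overline\cL^{\,n+1}=(\cL,\|\cdot\|)^{n+1}
 +\frac{(n+1)V}2\sum_{\sigma:F\to\bC}\En(u_{\mathrm{KE},\sigma}).
\end{equation}
The \emph{canonical height} $\hcan$ of a stable pair over $\oQ$ is the infimum of
$h(\cX,\cL)$ over all models over all fields of definition.
\end{definition}

Extending $F$ and normalizing does not increase $h(\cX,\cL)$, because the dualizing
sheaf of the normalization is contained in the pullback of the dualizing sheaf at the
generic points of the fibers. We may therefore always take $F$ as large as we like.

\begin{remark}
If $\mathcal D$ is the closure of the boundary of $X^\nu$, conductor included, then
$\sum a_EE=K_{\cX/\cO_F}+\mathcal D-\cL$. This gives the formula in the introduction.
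For $\cL=K_{\cX/\cO_F}+\mathcal D$ one recovers the height of \cite{AB24}, up to
normalization.

Odaka also lets the metric vary, which replaces $\En(u_{\mathrm{KE}})$ by $\Ma(u)$ in
\eqref{eq:change}. By Lemma~\ref{lem:duality} the infimum over $\cE^1$ is the same. If
only smooth metrics are allowed, the infimum of $\Ma$ lies between
$\En(u_{\mathrm{KE}})$ and $\Ma(0)$. The latter is uniformly bounded above by
Lemma~\ref{lem:estimates}(1), so Theorem~\ref{thm:main} holds for that variant too.
Unlike \cite{Oda18}, we do not ask models to be $\bQ$-Gorenstein. That restriction can
only increase the infimum, so it does not affect Corollary~\ref{cor:northcott}.
\end{remark}

\section{Logarithmic frames}\label{sec:frames}

In this section $f:(X,\Delta)\to S$ is a framed family over an algebraically closed
field of characteristic zero. The main result is the following.

\begin{proposition}\label{prop:frames}
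There are a smooth projective, possibly disconnected, variety $Y$, a birational
morphism $\pi:Y\to X$, and a finite affine open cover $\{W_\alpha\}$ of $Y$ with the
following property. On $W_\alpha$ there are a generator $\ell_\alpha$ of
$\pi^*\cO(rL)$ and nonzero regular functions $h_\alpha,x_{\alpha1},\dots,x_{\alpha n}$
such that
\begin{enumerate}
\item $\ell_\alpha=h_\alpha\,\eta_\alpha^{\,r}$ as relative forms, where
$\eta_\alpha=d\log x_{\alpha1}\wedge\dots\wedge d\log x_{\alpha n}$, and
\item the zeros of each $x_{\alpha i}$ lie in $\{h_\alpha=0\}\cup\pi^{-1}(B)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We treat each irreducible component $Z$ of $X$ separately. It dominates $S$, and it
meets the other components only inside $B$.

\smallskip\noindent\textsc{Step 1:} \emph{Toroidalization.}
Apply weak toroidalization \cite[Theorem 1.1]{ADK13} (see also \cite{AK00}) to
$Z\to S$ and the closed set $Z\cap B$. It gives projective birational morphisms
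$\pi:Y\to Z$ and $S'\to S$ from smooth varieties, reduced snc divisors $D\subset Y$ and
$T\subset S'$, and a compatible toroidal morphism $g:(Y,D)\to(S',T)$. Moreover
$\pi^{-1}(B)$ is a union of components of $D$, and $\pi$ is an open embedding on
$Y\setminus D$. As $g$ is locally a dominant toric morphism in characteristic zero,
\[
 \cQ=\Omega_Y(\log D)/g^*\Omega_{S'}(\log T)
\]
is locally free of rank $n$.

\smallskip\noindent\textsc{Step 2:} \emph{Comparing $\det\cQ$ with $L$.}
View a local generator of $\pi^*\cO(rL)$ as a rational section of $(\det\cQ)^r$, and
let $rG$ be its divisor. Thus
\[
 K_Y+D=\pi^*L+g^*(K_{S'}+T)+G .
\]
Over $X^\circ$, the divisor $G$ is the zero divisor of the determinant of
$\pi^*\Omega_{X/S}\to\cQ$. On $Y\setminus D$ this map is a surjection between vector
bundles of rank $n$, so $\Supp G\subset D$. Let $f':(X',\Delta')\to S'$ be the base
change of $f$. Then $Y$ maps birationally to a component of the normalization of $X'$,
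and the coefficients of $G$ along $D$ are log discrepancies of $(X',\Delta'+f'^*T)$.
Hence $G\ge0$ by (M1).

\smallskip\noindent\textsc{Step 3:} \emph{Discarding components of $D$.}
Let $D^+$ be the reduced divisor supported on $\Supp G\cup\pi^{-1}(B)$. We claim that
$\Omega_Y(\log D^+)\to\cQ$ is surjective.

Fix a closed point $y$. Let $D_1,\dots,D_m$ be the components of $D-D^+$ through $y$,
and let $C$ be the component of their intersection through $y$. The residues along
the $D_i$ give a surjection $\Omega_Y(\log D)|_C\to\cO_C^m$. Its kernel at $y$ is the
image of $\Omega_Y(\log D^+)$. The image of $g^*\Omega_{S'}(\log T)$ in $\cO_C^m$ is
the constant subbundle $\mathcal R$ spanned by the vectors $(\ord_{D_i}g^*T_j)_i$,
where $T_j$ runs through the components of $T$. So it suffices to show that
$\mathcal R=\cO_C^m$.

We have a surjection $\cQ|_C\to\cO_C^m/\mathcal R$ that kills all regular forms. The
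generic point of $C$ is not in $D^+$, because $D$ is snc. By Step 2,
$\pi^*\Omega_{X/S}\to\cQ$ is an isomorphism at that point, so $\cQ$ is generated there
by regular forms. The trivial bundle $\cO_C^m/\mathcal R$ is therefore zero, as
claimed.

\smallskip\noindent\textsc{Step 4:} \emph{Conclusion.}
Near $y$, the sheaf $\Omega_Y(\log D^+)$ is generated by the forms $d\log x$, where
$x$ is a unit or a local equation of a component of $D^+$. By Step 3, some $n$ of these
form a basis of $\cQ$ near $y$. Their wedge $\eta$ generates $\det\cQ$. A generator of
$\pi^*\cO(rL)$ is then $h\eta^r$ with $\operatorname{div}(h)=rG\ge0$. This gives (1)
and (2) near $y$, and finitely many such neighborhoods cover $Y$.
\end{proof}

\begin{remark}\label{rem:induction}
Choose a dense open set $Y^\circ\subset Y$ that maps isomorphically onto an open subset
of $X^\circ$ and avoids the zeros of all $x_{\alpha i}$. There is a dense open set
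$U\subset S$ such that $\pi(Y^\circ)$ is dense in $X_s$ for every $s\in U$. The
identities in Proposition~\ref{prop:frames} restrict to these fibers. An estimate that
is uniform for $s\in U$, and is proved for every framed family, holds uniformly on
$S$: pull the family back to resolutions of the components of $S\setminus U$ and use
induction on $\dim S$.
\end{remark}

Bounds in the opposite direction come from ordinary differentials. Let
$y_0,\dots,y_a$ be the coordinates on $\bP^a$. For an index $j$ and a set $I$ of $n$
other indices, put $t_i=y_i/y_j$ and $dt_I=\bigwedge_{i\in I}dt_i$.

\begin{lemma}\label{lem:jacobian}
The form $(y_j^{n+1}dt_I)^r$ is a global section of
$\cO(rL)\otimes\iota^*\cO(r(n+1))$ on the normalization $X^\nu$ of the total space.
\end{lemma}

\begin{proof}
The form $y_j^{n+1}dt_I$ is a global section of $\Omega^n_{\bP^a}(n+1)$. The wedge of a
regular $n$-form with a local generator of $K_S$ is a regular top form on the smooth
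locus of $X^\nu$. Since $L$ is the sum of $K_{X^\nu}-f^*K_S$ and an effective divisor,
our section is regular in codimension one, and hence everywhere.
\end{proof}

\section{The finite places}\label{sec:finite}

Let $f$ be a framed family over $\oQ$. The finitely many auxiliary objects used below
are defined over one number field $k$, and we consider only fields $F\supset k$. For
$s\in S(F)$, the \emph{reference model} $(\cX_0,\cL_0)$ of the fiber is the
normalization of the closure of $X_s$ in $(\bP^a\times\bP^b)_{\cO_F}$, with
$r\cL_0=\cO(1,-1)$. Put
\[
 h_1(s)=\overline\cL_0^{\,n+1}/[F:\bQ],
\]
computed with the K\"ahler--Einstein metrics. The goal of this section is the
following theorem.

\begin{theorem}\label{thm:finite}
There is an integer $N\ge1$ such that, for all $s\in S(\oQ)$,
\[
 |\hcan(X_s,\Delta_s)-h_1(s)|\le(n+1)V\log N .
\]
\end{theorem}

We need two lemmas. The first is standard.

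\begin{lemma}\label{lem:bounded}
Let $Y$ be a reduced projective $k$-scheme with a morphism to $\bP^a\times\bP^b$, and
let $A$ be the pullback of some $\cO(m,m')$, with its standard metrics. Let
$\{W_\alpha\}$ be an open cover of $Y$ and let $\sigma_\alpha\in H^0(W_\alpha,A)$.
There is an integer $N\ge1$ such that every point $y$ of $Y$ with values in a
non-archimedean valued extension of $k$ lies in some $W_\alpha$ with
$\|\sigma_\alpha(y)\|\le|N|^{-1}$.
\end{lemma}

\begin{proof}
Extend $Y$ to a flat projective $\cO_k$-scheme mapping to $\bP^a\times\bP^b$. Cover it
by finitely many affine open sets $\Spec R$ on which $A$ is trivial. By properness,
each $y$ satisfies $|u(y)|\le1$ for all $u\in R$, for one of these rings. Refine the
cover of $\Spec R_\bQ$ by principal open sets, take a partition of unity, and clear
denominators. We obtain finitely many $b_\beta\in R$ with $\sum b_\beta=N$, such that
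the open set $\{b_\beta\ne0\}$ of $\Spec R_\bQ$ lies in some $W_\alpha$ and
$b_\beta\sigma_\alpha\in R$. One of them has $|b_\beta(y)|\ge|N|$.
\end{proof}

\begin{lemma}\label{lem:dlog}
Let $E$ be a vertical prime divisor on a model $\cX$, and let $x_1,\dots,x_n$ be
nonzero rational functions on the component containing $E$. Then
$d\log x_1\wedge\dots\wedge d\log x_n$ has no pole along $E$ as a section of
$\omega_{\cX/\cO_F}$.
\end{lemma}

\begin{proof}
Let $R$ be the local ring of $E$, with uniformizer $z$. Write $\varpi=uz^e$, where
$\varpi$ is a uniformizer of the prime below $E$ and $u$ is a unit. Our form is an
$R$-linear combination of forms
\[
 du_1\wedge\dots\wedge du_n\quad\text{and}\quad
 d\log z\wedge du_2\wedge\dots\wedge du_n,\qquad u_i\in R .
\]
Write $R=P/J$, where $P$ is a local ring of an affine space over $\cO_F$. Both rings are
regular, so $J$ is generated by a part $g_1,\dots,g_m$ of a regular system of
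parameters. By adjunction, the order of an $n$-form $\eta$ in $\omega_{\cX/\cO_F}$ is
the order of $dg_1\wedge\dots\wedge dg_m\wedge\eta$ with respect to
$\det\Omega_{P/\cO_F}\otimes R$. Thus forms of the first kind have no pole. If $e=1$ we
take $z=\varpi$, and those of the second kind vanish.

Suppose $e\ge2$, and lift $u$ and $z$ to $P$. Since $P/\varpi$ is regular, the element
$\varpi-uz^e$ of $J$ is not in $\mathfrak m_P^2$. We may therefore take it as $g_1$.
Then $dg_1\wedge d\log z=-z^{e-1}du\wedge dz$ has no pole.
\end{proof}

Let $E$ be a vertical prime divisor on any model of $X_s$. Choose a rational section
$\ell_0$ of $rL$ whose reference norm is $1$ for the absolute value defined by $E$. Let
$ra^0_E$ be its order along $E$ as a section of $\omega_{\cX/\cO_F}^r$. On the
reference model, $a^0_E=a_E$.

\begin{proposition}\label{prop:discrepancy}
There is an integer $N\ge1$, depending only on the framed family, such that
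\begin{enumerate}
\item $a_E^0\ge-\ord_E(N)$ for every vertical prime divisor $E$ on every model of every
fiber, and
\item $a_E^0\le\ord_E(N)$ if $E$ lies on a reference model.
\end{enumerate}
\end{proposition}

\begin{proof}
Both statements are preserved when $N$ is replaced by a multiple.

(1) By Remark~\ref{rem:induction} we may assume that $s\in U$. By
Proposition~\ref{prop:frames}, $\eta_\alpha^{-r}=h_\alpha\ell_\alpha^{-1}$ is a regular
section of $\pi^*\cO(-rL)$ on $W_\alpha$. Apply Lemma~\ref{lem:bounded} to these
sections. Take for $y$ the generic point of the relevant component of $X_s$, which lies
in $Y^\circ$, with the absolute value given by $E$. For some $\alpha$ we obtain
$\ell_0=h\,\eta_\alpha^{\,r}$ on that component, with $\ord_Eh\ge-\ord_EN$. Now (1)
follows from Lemma~\ref{lem:dlog}.

(2) For some integer $N_0$, the morphism $f$ and its framing spread out over
$\cO_k[1/N_0]$ with the following properties. The base is projective, $f$ is flat,
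$(\iota,f)$ is a closed embedding, $X^\circ$ is smooth over the base and dense in all
fibers, and $\cO(1,-1)\simeq(\Omega^n_{X/S})^r$ on $X^\circ$. Away from $N_0$, the
closure of $X_s$ is the pullback of this family along the integral point extending $s$.
Hence $a_E^0=0$ if the residue characteristic of $E$ does not divide $N_0$.

Suppose that $E$ lies over a prime $\fp$ dividing $N_0$, with multiplicity $e$. As
$E\to\bP^a$ is finite, we can choose $j$ and $I$ so that $y_j$ does not vanish
identically on $E$ and the $t_i$, $i\in I$, are algebraically independent on $E$. The
local ring $R$ of $E$ then dominates the discrete valuation ring
$A=\cO_F[t_i:i\in I]_{(\fp)}$. The extension of fraction fields has degree at most $d$,
by B\'ezout's theorem. By duality for finite morphisms, the order of $dt_I$ in
$\omega_{\cX_0/\cO_F}$ is the exponent $\delta$ of the different of $R$ over $A$.

Let $m\le d$ be the degree of the extension of completions, let $\varpi$ be a
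uniformizer at $\fp$, and put $q=\lfloor\delta/e\rfloor$. The element $\varpi^{-q}$
lies in the inverse different, so its trace $m\varpi^{-q}$ is integral. Thus
$q\le\ord_\fp m$, and
\[
 \delta\le e-1+\ord_E(m)\le\ord_E(N_0\cdot d!).
\]
This holds even if the residue field extension is inseparable. Finally,
Lemmas~\ref{lem:jacobian} and~\ref{lem:bounded} give an integer $N_1$, independent of
$s$ and $E$, such that $(dt_I)^r=g\ell_0$ with $\ord_Eg\ge-\ord_EN_1$. Therefore
$a_E^0=\delta-\frac1r\ord_Eg\le\ord_E(N_0N_1\,d!)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $N$ be as in Proposition~\ref{prop:discrepancy}. For every model,
\begin{equation}\label{eq:sum}
 \sum_E\ord_E(N)\,(\cL^n\cdot E)=[F:\bQ]\,V\log N .
\end{equation}
So part (2) of the proposition gives $h(\cX_0,\cL_0)\le h_1(s)+(n+1)V\log N$.

Now let $(\cX,\cL)$ be any model. Choose a normal flat projective $\cO_F$-scheme with
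generic fiber $X_s^\nu$ that dominates $\cX$ and $\cX_0$. On it $\cL=\cL_0+\Gamma$ for
a vertical $\bQ$-Cartier divisor $\Gamma$. The local Hodge index theorem
\cite[Theorem 2.1]{YZ17} says that the intersection of $\Gamma^2$ with $n-1$ relatively
nef classes is at most zero. Hence $\Gamma\cdot\cL^j\cdot\cL_0^{n-j}$ is non-increasing
in $j$, and
\[
 \overline\cL^{\,n+1}-\overline\cL_0^{\,n+1}
 =\sum_{j=0}^n\Gamma\cdot\cL^j\cdot\cL_0^{n-j}
 \ge(n+1)\,\Gamma\cdot\cL^n
 =(n+1)\sum_{E\subset\cX}\ord_E(\Gamma)\,(\cL^n\cdot E).
\]
The last equality holds because $\cL^n$ is zero on divisors that are exceptional over
$\cX$. Since $a_E+\ord_E\Gamma=a_E^0$, it follows that
\[
 h(\cX,\cL)\ge h_1(s)+\frac{n+1}{[F:\bQ]}\sum_{E\subset\cX}a_E^0\,(\cL^n\cdot E)
 \ge h_1(s)-(n+1)V\log N,
\]
by Proposition~\ref{prop:discrepancy}(1) and \eqref{eq:sum}.
\end{proof}

\begin{remark}
The argument works one prime at a time. It shows that at every prime not dividing $N$
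the reference model minimizes the height, simultaneously for all fibers.
\end{remark}

\section{The infinite places}\label{sec:infinite}

Let $f$ be a framed family over $\bC$ for which $\iota$ is an embedding, and regard $X$
as a subset of $\bP^a$. Along the fibers, the reference metric has curvature
$\omega=\omega_{\mathrm{FS}}/r$. We write $\mu_s$, $\En_s$, $\Di_s$ and $u_s$ for the
volume form, the two functionals and the K\"ahler--Einstein potential of the fiber
over $s$. Constants denoted by $C$ are independent of $s$.

\begin{theorem}\label{thm:continuity}
The function $\gamma(s)=\En_s(u_s)$ is continuous on $S(\bC)$.
\end{theorem}

\begin{corollary}\label{cor:metric}
The metric on $\lambda$ induced by the K\"ahler--Einstein metrics of the fibers is
continuous on $M(\bC)$.
\end{corollary}

The rest of the section is devoted to their proofs.

\begin{notation}
Choose forms $Q_i$ of a common degree $m$ whose common zero set is $B$, scaled so that
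$\sum\|Q_i\|^2\le1/2$ for the Fubini--Study norm. Put
\[
 \psi=\frac1{rm}\log\sum_i\|Q_i\|^2,\qquad \rho=1-\psi,\qquad w=-\rho^{1/4}.
\]
Then $\psi$ is $\omega$-psh, $\rho\ge1$, and the sets $X\cap\{\rho\le T\}$ are compact
subsets of $X^\circ$.
\end{notation}

\begin{lemma}\label{lem:estimates}
For all $s\in S(\bC)$:
\begin{enumerate}
\item $\omega^n\le C\mu_s$ on $X_s^\circ$;
\item $\int_{X_s}\rho\,\omega^n\le C$;
\item $\int_{X_s}\rho^{-2n}\mu_s\le C$;
\item $w$ is $\omega$-psh and $\En_s(w)\ge-C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Where $|y_j|$ is the largest coordinate, we have
$\omega^n\le C\sum_I|dt_I|^2=C\sum_I\|dt_I\|^2\mu_s$. The norms $\|dt_I\|$ are bounded
there by Lemma~\ref{lem:jacobian}.

(2) Fix $s_0$. Since $B$ contains no component of $X_{s_0}$, some linear combination $Q$
of the $Q_i$ vanishes identically on no component of $X_{s_0}$. The integral
$\int_{X_s}\log\|Q\|\,\omega^n$ is then finite and continuous near $s_0$, by the
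continuity of fiber integrals with logarithmic singularities
\cite[\S1.5]{BGS94}. As $\rho\le C-C\log\|Q\|$, this gives a bound near $s_0$, and $S$
is compact.

(3) The estimate makes sense after any base change, with $\rho$ pulled back. By
Remark~\ref{rem:induction} we may therefore assume that $s\in U$, and integrate over
$Y^\circ_s$. Cover $Y$ by compact sets $K_\alpha\subset W_\alpha$. Fix $\alpha$, drop it
from the notation, and choose $A$ with $|x_i|\le A/3$ on $K$ for all $i$.

By Proposition~\ref{prop:frames}(2) and the Nullstellensatz, a power of each
$h\,\pi^*Q_j$ is divisible by $x_i$. Hence on $K$
\[
 \log\frac A{|x_i|}\le C\Big(\rho+\log^+\frac1{|h|}\Big)
 \le C\rho\,\Big(1+\log^+\frac1{|h|}\Big).
\]
The function $|h|^{2/r}(1+\log^+(1/|h|))^{2n}$ is bounded on $K$, and
$\mu_s\le C|h|^{2/r}|\eta|^2$ there by Proposition~\ref{prop:frames}(1). It follows
that
\[
 \rho^{-2n}\mu_s\le C\,\frac{|dx_1\wedge\dots\wedge dx_n|^2}
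 {\prod_i|x_i|^2\log^2(A/|x_i|)}\qquad\text{on }K\cap Y^\circ_s .
\]
The right side is the pullback by $(x_1,\dots,x_n)$ of a volume form of finite mass on
the polydisc of radius $A/3$. The number of isolated points in a fiber of
$W\to S\times\mathbb A^n$ is bounded. So the area formula bounds the integral
independently of $s$.

(4) For $0<\varepsilon\le1/2$, replace $\sum\|Q_i\|^2$ by
$\varepsilon+\sum\|Q_i\|^2$. Then $\psi$ is smooth, $\omega$-psh and at most zero, and
(2) still holds. The resulting functions $w$ decrease to the original one as
$\varepsilon\to0$. It is enough to bound their energies uniformly, so we assume that
$\psi$ is smooth.

For a function $\chi$ of one variable,
\[
 \omega+dd^c\chi(\psi)
 =(1-\chi')\,\omega+\chi'\,\omega_\psi+\chi''\,d\psi\wedge d^c\psi .
\]
For $w$ the pair $(\chi',\chi'')$ is $(\frac14\rho^{-3/4},\frac3{16}\rho^{-7/4})$. For
$w_1=-\rho^{1/2}$ it is $(\frac12\rho^{-1/2},\frac14\rho^{-3/2})$. Thus both functions
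are $\omega$-psh, and $\omega_w\le\omega+|w|^{-1}\omega_{w_1}$. Since $|w|\ge1$, we get
\[
 \int_{X_s}|w|\,\omega_w^j\wedge\omega^{n-j}
 \le\int_{X_s}|w|\,\omega^n
 +\sum_{i=1}^j\binom ji\int_{X_s}\omega_{w_1}^i\wedge\omega^{n-i}
 \le\int_{X_s}\rho\,\omega^n+2^nV .
\]
Now apply (2).
\end{proof}

By (3), the integrals $\int e^w\mu_s$ are bounded. With (4) and
Lemma~\ref{lem:duality} this already gives
\begin{equation}\label{eq:lower}
 \gamma(s)\ge\Di_s(w)\ge-C .
\end{equation}
We also record that if $u$ is $\omega$-psh on a fiber, $\int e^u\mu_s\le1$ and
$0<\delta<1$, then $u^\delta:=(1-\delta)u+\delta w$ satisfies
\begin{equation}\label{eq:perturb}
 \En_s(u^\delta)\ge(1-\delta)\En_s(u)-C\delta,\qquad
 \log\int e^{u^\delta}\mu_s\le C\delta .
\end{equation}
These follow from the concavity of $\En_s$ and from H\"older's inequality.

\begin{lemma}\label{lem:smooth}
Let $v$ be a smooth $\omega$-psh function on $\bP^a$ and let $0<\delta<1$. Then
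$\En_s(v)$ and $\int e^{(1-\delta)v+\delta w}\mu_s$ are continuous in $s$.
\end{lemma}

\begin{proof}
Since $X^\circ\to S$ is a submersion, the integrals are continuous after inserting a
continuous cutoff function with compact support in $X^\circ$. The contribution of
$\{\rho>T\}$ is $O(1/T)$, uniformly in $s$. For the energy this is
Lemma~\ref{lem:estimates}(2). For the second integral it is
Lemma~\ref{lem:estimates}(3), because $e^{\delta w}\rho^{2n+1}$ is bounded.
\end{proof}

\begin{lemma}\label{lem:approximation}
Let $u$ be an $\omega$-psh function on $X_s^\circ$ that is bounded above, and let
$0<\delta<1$. There are smooth $\omega$-psh functions $v_j$ on $\bP^a$ that decrease to
$u^\delta=(1-\delta)u+\delta w$ on $X^\circ_s$.
\end{lemma}

\begin{proof}
Extend $u^\delta$ by $-\infty$ on $B\cap X_s$. The function $\max(u^\delta,-j)$ is
constant near $B\cap X_s$, so it is $\omega$-psh on the singular space $X_s$. Decreasing
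limits of psh functions on a complex space are psh, by the characterization through
analytic discs \cite{FN80}. Hence $u^\delta$ is $\omega$-psh on $X_s$. By
\cite[Theorem B]{CGZ13}, every $\omega$-psh function on an analytic subvariety of
$\bP^a$ extends to an $\omega$-psh function on $\bP^a$. There it is a decreasing limit
of smooth ones by Demailly's regularization.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:continuity}]
Fix a point $0\in S(\bC)$ and $0<\delta<1$.

\smallskip\noindent\textsc{Step 1:} \emph{Lower semicontinuity.}
Choose $v_j$ decreasing to $u_0^\delta$ by Lemma~\ref{lem:approximation}, and put
$\varphi_j=(1-\delta)v_j+\delta w$. By Lemma~\ref{lem:duality} and concavity,
\[
 \gamma(s)\ge\Di_s(\varphi_j)\ge(1-\delta)\En_s(v_j)-C\delta-\log\int e^{\varphi_j}\mu_s .
\]
The right side is continuous in $s$ by Lemma~\ref{lem:smooth}, so its value at $0$ is a
lower bound for $\liminf_{s\to0}\gamma(s)$. By \eqref{eq:perturb},
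$\En_0(v_j)\ge(1-\delta)\gamma(0)-C\delta$. On $X_0$ the functions $\varphi_j$ decrease
to $u_0^{\delta'}$, where $\delta'=2\delta-\delta^2$. Dominated convergence and
\eqref{eq:perturb} give $\lim_j\log\int e^{\varphi_j}\mu_0\le2C\delta$. Therefore
\[
 \liminf_{s\to0}\gamma(s)\ge(1-\delta)^2\gamma(0)-4C\delta .
\]
Let $\delta\to0$.

\smallskip\noindent\textsc{Step 2:} \emph{Bounds for the potentials.}
By Lemma~\ref{lem:estimates}(1) there is a constant $A$ with $e^A\mu_s\ge2\MA(0)$ for
all $s$. The comparison principle \eqref{eq:compare} and the equation
$\MA(u_s)=e^{u_s}\mu_s$ give
\[
 \int_{\{u_s>A\}}\MA(u_s)\le\int_{\{u_s>A\}}\MA(0)\le\frac12\int_{\{u_s>A\}}\MA(u_s).
\]
So $\{u_s>A\}$ has measure zero, and $u_s\le A$. By \eqref{eq:concave} and
\eqref{eq:lower} we also have $\int u_s\MA(0)\ge\gamma(s)\ge-C$. Thus
$\int_{X_s}|u_s|\,\omega^n$ is bounded.

\smallskip\noindent\textsc{Step 3:} \emph{Upper semicontinuity.}
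Let $s_i\to0$ be a sequence along which $\gamma$ tends to its upper limit $\gamma^*$.
Cover $X_0^\circ$ by countably many charts in which $f$ is a product. By Step 2 and the
compactness of psh functions, a subsequence of $u_{s_i}$ converges in
$L^1_{\mathrm{loc}}$ and almost everywhere in each chart. The limits agree on overlaps,
since they describe the weak limit of the measures $u_{s_i}\omega^n$ on $X^\circ$. They
define an $\omega$-psh function $u\le A$ on $X^\circ_0$, which extends to a resolution
of $X_0^\nu$. By Fatou's lemma, $\int e^u\mu_0\le1$.

Choose $v_j$ decreasing to $u^\delta$ by Lemma~\ref{lem:approximation}. By
\eqref{eq:perturb} and \eqref{eq:concave},
\[
 (1-\delta)\gamma(s_i)-C\delta\le\En_{s_i}(u_{s_i}^\delta)
 \le\En_{s_i}(v_j)+\int_{X_{s_i}}(u_{s_i}^\delta-v_j)\MA(v_j).
\]
Fix $j$. Let $0\le\zeta\le1$ be continuous, with compact support in $X^\circ$, and equal
to $1$ on $\{\rho\le T\}$. The part of the last integral with weight $\zeta$ converges to
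$\int\zeta\,(u^\delta-v_j)\MA(v_j)\le0$. The part with weight $1-\zeta$ is at most
$C_j/T$, by Lemma~\ref{lem:estimates}(2) and the upper bound for $u_{s_i}$. Letting
$i\to\infty$ and then $T\to\infty$, we obtain $(1-\delta)\gamma^*-C\delta\le\En_0(v_j)$.

Now let $j\to\infty$. We find that $u^\delta\in\cE^1$ and, by Lemma~\ref{lem:duality}
and \eqref{eq:perturb},
\[
 (1-\delta)\gamma^*-C\delta\le\En_0(u^\delta)
 \le\gamma(0)+\log\int e^{u^\delta}\mu_0\le\gamma(0)+C\delta .
\]
Letting $\delta\to0$ gives $\gamma^*\le\gamma(0)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:metric}]
On $S$, the metric in question is the Deligne pairing of the reference metrics,
multiplied by $\exp(-\frac12(n+1)V\gamma)$. The Deligne pairing of smooth metrics is
continuous \cite{Zha96,Mor99}, and $\gamma$ is continuous by
Theorem~\ref{thm:continuity}. The product does not depend on the reference metric, and
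it is preserved by isomorphisms of fibers because the K\"ahler--Einstein metric is
unique. So it descends to $M(\bC)$. The surjection in (M2) is proper, hence a
topological quotient map, and continuity descends as well.
\end{proof}

\section{Comparison of heights}\label{sec:heights}

\begin{theorem}\label{thm:comparison}
Let $f:(X,\Delta)\to S$ be a stable family over a smooth projective variety over $\oQ$,
with CM line bundle $\lambda$. Then $\hcan(X_s,\Delta_s)=h_\lambda(s)+O(1)$ on $S(\oQ)$.
\end{theorem}

\begin{proof}
Choose a framing for which $\iota$ is an embedding, and a number field $k$ as in
Section~\ref{sec:finite}. For $s\in S(F)$ put
$h_0(s)=(\cL_0,\|\cdot\|)^{n+1}/[F:\bQ]$. By Theorem~\ref{thm:finite},
$\hcan=h_1+O(1)$. By \eqref{eq:change}, the difference $h_1(s)-h_0(s)$ is
$\frac12(n+1)V$ times an average of values of the functions $\gamma$ belonging to the
finitely many embeddings $k\to\bC$. These functions are bounded by
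Theorem~\ref{thm:continuity}. It remains to compare $h_0$ with $h_\lambda$.

Let $H=\jmath^*\cO(1)$, and let $\operatorname{ht}(X_s)$ be the arithmetic degree of the
closure of $X_s$ in $\bP^a$ for the Fubini--Study metric, divided by $[F:\bQ]$. Since
$r\cL_0=\cO(1,-1)$ and $\jmath\circ f$ is constant on $X_s$,
\[
 r^{n+1}h_0(s)=\operatorname{ht}(X_s)-(n+1)d\,h_H(s)+O(1).
\]
The number $\operatorname{ht}(X_s)$ differs from the Weil height of the Chow form of
$X_s$ by an amount bounded in terms of $a$, $n$ and $d$ \cite[\S4.3]{BGS94}. The Chow
forms define a morphism from $S$ to a projective space, under which $\cO(1)$ pulls back
to the Deligne pairing of $n+1$ copies of $\iota^*\cO(1)=rL+f^*H$ \cite[\S1]{Zha96}.
This pairing is $r^{n+1}\lambda+(n+1)dH$. By the functoriality of Weil heights,
\[
 \operatorname{ht}(X_s)=r^{n+1}h_\lambda(s)+(n+1)d\,h_H(s)+O(1).
\]
Hence $h_0=h_\lambda+O(1)$.
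\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:northcott}]
Apply Theorem~\ref{thm:comparison} to the finitely many families in (M2). Every point of
$M(\oQ)$ lifts to one of their bases, and $\lambda$ pulls back to their CM line bundles.
This proves Theorem~\ref{thm:main}.

A stable pair over $F$ gives a point of $M(F)$. So the pairs in
Corollary~\ref{cor:northcott} give points of bounded degree on which $h_\lambda$ is
bounded above. Since $M$ is projective and $\lambda$ is ample, Northcott's theorem shows
that there are finitely many such points. Each is a single isomorphism class over $\oQ$.
\end{proof}

\begin{thebibliography}{BBGZ13}

\bibitem[AB24]{AB24} R.~Andreasson and R.~J.~Berman, \emph{Canonical heights, periods and
the Hurwitz zeta function}, arXiv:2406.19785.

\bibitem[ADK13]{ADK13} D.~Abramovich, J.~Denef and K.~Karu, \emph{Weak toroidalization
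over non-closed fields}, Manuscripta Math. \textbf{142} (2013).

\bibitem[AK00]{AK00} D.~Abramovich and K.~Karu, \emph{Weak semistable reduction in
characteristic $0$}, Invent. Math. \textbf{139} (2000).

\bibitem[BBGZ13]{BBGZ13} R.~J.~Berman, S.~Boucksom, V.~Guedj and A.~Zeriahi, \emph{A
variational approach to complex Monge--Amp\`ere equations}, Publ. Math. IH\'ES
\textbf{117} (2013).

\bibitem[BEGZ10]{BEGZ10} S.~Boucksom, P.~Eyssidieux, V.~Guedj and A.~Zeriahi,
\emph{Monge--Amp\`ere equations in big cohomology classes}, Acta Math. \textbf{205}
(2010).

\bibitem[BG14]{BG14} R.~J.~Berman and H.~Guenancia, \emph{K\"ahler--Einstein metrics on
stable varieties and log canonical pairs}, Geom. Funct. Anal. \textbf{24} (2014).

\bibitem[BGS94]{BGS94} J.-B.~Bost, H.~Gillet and C.~Soul\'e, \emph{Heights of projective
varieties and positive Green forms}, J. Amer. Math. Soc. \textbf{7} (1994).

\bibitem[CGZ13]{CGZ13} D.~Coman, V.~Guedj and A.~Zeriahi, \emph{Extension of
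plurisubharmonic functions with growth control}, J. Reine Angew. Math. \textbf{676}
(2013).

\bibitem[DGG23]{DGG23} E.~Di Nezza, V.~Guedj and H.~Guenancia, \emph{Families of singular
K\"ahler--Einstein metrics}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem[Fal83]{Fal83} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten
\"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983).

\bibitem[FN80]{FN80} J.~E.~Forn{\ae}ss and R.~Narasimhan, \emph{The Levi problem on
complex spaces with singularities}, Math. Ann. \textbf{248} (1980).

\bibitem[Fuj18]{Fuj18} O.~Fujino, \emph{Semipositivity theorems for moduli problems},
Ann. of Math. \textbf{187} (2018).

\bibitem[HMX18]{HMX18} C.~D.~Hacon, J.~McKernan and C.~Xu, \emph{Boundedness of moduli of
varieties of general type}, J. Eur. Math. Soc. \textbf{20} (2018).

\bibitem[Kol23]{Kol23} J.~Koll\'ar, \emph{Families of varieties of general type},
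Cambridge Tracts in Mathematics 231, Cambridge University Press, 2023.

\bibitem[KP17]{KP17} S.~J.~Kov\'acs and Zs.~Patakfalvi, \emph{Projectivity of the moduli
space of stable log-varieties and subadditivity of log-Kodaira dimension}, J. Amer. Math.
Soc. \textbf{30} (2017).

\bibitem[MN15]{MN15} M.~Musta\c{t}\u{a} and J.~Nicaise, \emph{Weight functions on
non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom.
\textbf{2} (2015).

\bibitem[Mor99]{Mor99} A.~Moriwaki, \emph{The continuity of Deligne's pairing}, Int.
Math. Res. Not. (1999).

\bibitem[Oda18]{Oda18} Y.~Odaka, \emph{Canonical K\"ahler metrics and arithmetics:
generalizing Faltings heights}, Kyoto J. Math. \textbf{58} (2018), arXiv:1508.07716.

\bibitem[PX17]{PX17} Zs.~Patakfalvi and C.~Xu, \emph{Ampleness of the CM line bundle on
the moduli space of canonically polarized varieties}, Algebr. Geom. \textbf{4} (2017).

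\bibitem[SSW20]{SSW20} J.~Song, J.~Sturm and X.~Wang, \emph{Continuity of the
Weil--Petersson potential}, preprint, 2020.

\bibitem[Tem16]{Tem16} M.~Temkin, \emph{Metrization of differential pluriforms on
Berkovich analytic spaces}, in: Nonarchimedean and tropical geometry, Simons Symposia,
Springer, 2016.

\bibitem[Wol90]{Wol90} S.~A.~Wolpert, \emph{The hyperbolic metric and the geometry of the
universal curve}, J. Differential Geom. \textbf{31} (1990).

\bibitem[WX14]{WX14} X.~Wang and C.~Xu, \emph{Nonexistence of asymptotic GIT
compactification}, Duke Math. J. \textbf{163} (2014).

\bibitem[YZ17]{YZ17} X.~Yuan and S.-W.~Zhang, \emph{The arithmetic Hodge index theorem
for adelic line bundles}, Math. Ann. \textbf{367} (2017).

\bibitem[Zha96]{Zha96} S.-W.~Zhang, \emph{Heights and reductions of semi-stable
varieties}, Compositio Math. \textbf{104} (1996).

\end{thebibliography}

\end{document}
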